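\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Ext}{Ext}
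\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Analyticity of the Singular Set]{Analyticity of the Singular Set\\ in the Thin Obstacle Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the thin obstacle problem in $\R^{n+1}$ with weight $|x_{n+1}|^a$, $a\in(-1,1)$, and analytic obstacle. We prove that, outside a set of Hausdorff dimension at most $n-2$, the singular set is a real analytic manifold of dimension $n-1$. Near this manifold there are no other contact points, and the solution is analytic. The same holds for the $m$-dimensional stratum of points of frequency two, outside a set of dimension at most $m-1$. These bounds are attained. Previously, the same sets were known to be covered by $C^2$ manifolds, with exceptional sets of the same size.

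The main tool is a family of monotonicity formulae, one for each even order, which yields a strong unique continuation theorem for the force exerted by the obstacle. The proof also applies to every stratum of the singular set in the classical obstacle problem with analytic data in dimension three or higher.
\end{abstract}
\maketitle

\section{Introduction}

The thin obstacle problem describes an elastic body resting on a rigid support. Through the extension in \cite{CS07}, its weighted version is also the local form of the obstacle problem for the fractional Laplacian. The free boundary may have singular points, and these can fill a set as large as the set of regular points.

The known regularity theorems for the singular set are covering theorems. They place it inside manifolds of some smoothness, but they do not say which part of these manifolds it occupies. For $C^\infty$ obstacles, it can occupy any closed part. In this work, we show that for analytic obstacles the singular set is itself an analytic manifold, once a lower dimensional subset is removed.

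\subsection{The Thin Obstacle Problem}

Let $n\ge2$ and $a\in(-1,1)$. Write $X=(x,y)\in\R^n\times\R$ and $L_au:=\operatorname{div}(|y|^a\nabla u)$. We consider local minimizers of $\int|\nabla u|^2|y|^a$ among functions that are even in $y$ and lie above an analytic obstacle $\varphi$ on the \emph{thin space} $\{y=0\}$. Locally, $\varphi$ has an even, analytic, $a$-harmonic extension (see (P3) below). Our results are local, so we subtract this extension and study solutions $u\in W^{1,2}(B_1,|y|^a)$ to
\begin{equation}\label{eq:TOP}
\left\{\begin{array}{rcll}
u&\ge&0&\text{on }B_1\cap\{y=0\}\\
L_au&\le&0&\text{in }B_1\\
L_au&=&0&\text{in }B_1\setminus\Lambda(u)\\
u(x,y)&=&u(x,-y)&\text{in }B_1.
\end{array}\right.
\end{equation}
Here $\Lambda(u):=\{(x,0):u(x,0)=0\}$ is the \emph{contact set}. Its boundary $\Gamma(u)$ in the thin space is the \emph{free boundary}. Our results apply, in particular, to the obstacle problem for $(-\Delta)^s$ with $s=(1-a)/2$.

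\subsection{Known Results}

\subsubsection{The Free Boundary}
Free boundary points are classified by Almgren's frequency. Those of frequency $1+s$ form the set $\Reg(u)$, which is open in $\Gamma(u)$ and is an analytic $(n-1)$-dimensional manifold \cite{ACS08,CSS08,KRS19}. The \emph{singular set} $\Sing(u)$ consists of the free boundary points at which $\Lambda(u)$ has zero $\cH^n$-density. Garofalo and Petrosyan \cite{GP09} and Garofalo and Ros-Oton \cite{GR19} proved that $\Sing(u)=\bigcup_{\kappa\in2\N}\Sigma_\kappa$, where $\Sigma_\kappa$ is the set of points $X$ at which
\[
p_X:=\lim_{r\downarrow0}r^{-\kappa}u(X+r\,\cdot\,)
\]
exists and is a non-zero, $\kappa$-homogeneous, $a$-harmonic polynomial. This polynomial is even in $y$ and non-negative on the thin space. Its \emph{spine} $L(p_X)\subset\R^n$ is the space of directions along which $p_X(\cdot,0)$ is constant. They also proved that each stratum
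\[
\Sigma_\kappa^m:=\{X\in\Sigma_\kappa:\dim L(p_X)=m\},\qquad 0\le m\le n-1,
\]
is covered by countably many $m$-dimensional $C^1$ manifolds. For $a=0$, logarithmic moduli of continuity were obtained in \cite{CSV20,SY23}.

Following \cite{FJ21}, the problem is called \emph{non-degenerate} if, after reduction to zero boundary data, the obstacle satisfies $\Delta\varphi\le-c<0$. In this case $\Gamma(u)=\Reg(u)\cup\Sigma_2$ by \cite{BFR18}.

\subsubsection{Higher Regularity of the Singular Set}
The closest earlier work is that of Fern\'andez-Real and Jhaveri \cite{FJ21}, who built on the ideas of Figalli and Serra \cite{FS19}. They proved that if $\kappa=2$ or $m=n-1$, then $\Sigma^m_\kappa$ is covered by countably many $m$-dimensional $C^2$ manifolds, up to a set of dimension at most $m-1$ (countable if $m=1$). In the non-degenerate case, locally one manifold suffices. For $a<0$, they also covered all of $\Sigma_\kappa^{n-1}$ by $C^{1,\alpha}$ manifolds.

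For $a=0$, Franceschini and Serra \cite{FrSe24} covered the whole free boundary by $C^{1,1}$ manifolds, up to a set of dimension $n-2$. They raised the question of $C^\infty$ regularity. They also predicted that, at singular points outside a set of dimension $n-2$, the solution is tangent to the obstacle to infinite order.

In the classical obstacle problem, Franceschini and Zato\'n \cite{FZ25}, following \cite{FS19,FRS20}, covered the singular set locally by one $C^\infty$ hypersurface, up to a set of dimension $n-2$. For analytic data in the plane, Sakai \cite{Sak93} used complex analysis to show that the singular set consists of isolated points and analytic arcs. We know of no earlier analyticity result for the singular set in higher dimensions, in either problem.

\subsection{Main Results}

\begin{definition}\label{def:an}
A point of $\Sigma_\kappa^m$ is \emph{analytic} if it has a neighborhood in $\R^{n+1}$ in which $u$ is real analytic, $L_au=0$, and $\Lambda(u)=\Sigma_\kappa^m$ is an $m$-dimensional real analytic manifold.
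\end{definition}

As in \cite{FJ21}, we consider the points whose blow-up vanishes, in the thin space, only on its spine:
\[
\tilde\Sigma_\kappa^m:=\{X\in\Sigma_\kappa^m:p_X(x,0)>0\text{ for all }x\notin L(p_X)\}.
\]
If $\kappa=2$ or $m=n-1$, then $\tilde\Sigma_\kappa^m=\Sigma_\kappa^m$. So the next theorem includes every stratum for which the $C^2$ covering was known.

\begin{theorem}\label{thm:main}
Let $u$ solve \eqref{eq:TOP}, let $\kappa\in2\N$, and let $E_{\kappa,m}$ be the set of points of $\tilde\Sigma_\kappa^m$ that are not analytic. Then,
\begin{enumerate}[(i)]
\item $E_{\kappa,0}$ is empty.
\item Every point of $E_{\kappa,1}$ is isolated in $\Sigma_\kappa^1$.
\item For each $m\in\{1,\dots,n-1\}$, $\dim_\cH E_{\kappa,m}\le m-1$.
\end{enumerate}
\end{theorem}

For the singular set as a whole, no assumption on the blow-ups is needed.

\begin{corollary}\label{cor:general}
Let $u$ solve \eqref{eq:TOP}. There is a relatively closed set $E\subset\Sing(u)$ with $\dim_\cH E\le n-2$, countable if $n=2$, such that $\Sing(u)\setminus E$ is an $(n-1)$-dimensional real analytic manifold. This manifold is relatively open in $\Lambda(u)$, and $u$ is analytic and $a$-harmonic in a neighborhood of it.
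\end{corollary}

Thus, the obstacle exerts no force at all near $\Sing(u)\setminus E$, which is a strong form of the prediction in \cite{FrSe24}. In particular, the singular set cannot be a Cantor set of dimension larger than $n-2$.

\begin{corollary}\label{cor:nondeg}
In the non-degenerate case, the whole free boundary is an $(n-1)$-dimensional real analytic manifold outside a relatively closed set of Hausdorff dimension at most $n-2$, which is countable if $n=2$.
\end{corollary}

The same proof gives a higher dimensional counterpart of Sakai's description of the singular set.

\begin{theorem}\label{thm:classical}
Let $n\ge3$, and let $u\ge0$ solve $\Delta u=\phi\chi_{\{u>0\}}$ in a ball of $\R^n$, with $\phi>0$ analytic. For $1\le m\le n-1$, let $\Sigma^m$ be the set of singular points whose quadratic blow-up has an $m$-dimensional kernel. There is a set $E_m\subset\Sigma^m$ with $\dim_\cH E_m\le m-1$ such that, near each point of $\Sigma^m\setminus E_m$, $u$ is analytic and $\{u=0\}=\Sigma^m$ is an $m$-dimensional analytic manifold. The points of $E_1$ are isolated in $\Sigma^1$.
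\end{theorem}

\begin{remark}
The dimension bounds are attained. Write $x=(t,z)\in\R^m\times\R^{n-m}$. The even $a$-harmonic extension of $|z|^\kappa+t_1^{\kappa+2}$ solves \eqref{eq:TOP}, and for it $\Lambda(u)=E_{\kappa,m}=\{z=0,\,t_1=0\}$.

Analyticity of the obstacle cannot be weakened to smoothness. If $\psi\ge0$ is smooth, then $u\equiv0$ is a solution for the obstacle $-x_n^2-\psi(x_1,\dots,x_{n-1})$. Its contact set can be any closed subset of $\{x_n=0\}$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} is false with $\Sigma_\kappa^m$ in place of $\tilde\Sigma_\kappa^m$. For the extension of $x_1^2x_2^2$, every point of $\Sigma_4^{n-2}$ is a limit of points of $\Sigma_2$. We do not know whether the sets $\Sigma_\kappa^m\setminus\tilde\Sigma_\kappa^m$ can be covered by $m$-dimensional analytic manifolds up to dimension $m-1$. They occur only if $\kappa\ge4$ and $m\le n-2$, and they are part of the set $E$ in Corollary~\ref{cor:general}.
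\end{remark}

\subsection{Strategy of the Proof}

Set $\alpha:=n-1+a$. On the thin space, $u$ is an analytic function plus the potential of a \emph{non-negative} measure, with kernel $|x|^{-\alpha}$. Suppose for a moment that this measure, $\nu$, lies on a flat spine $\R^m$. On the spine, $u$ equals $g=h+|\cdot|^{-\alpha}*\nu$ with $h$ analytic. If $g$ and $\nu$ vanish to infinite order at $0$, then
\[
0=\Delta^kg(0)=\Delta^kh(0)+\prod_{i=0}^{k-1}(\alpha+2i)(\alpha+2i+2-m)\int|t|^{-\alpha-2k}\dd\nu(t).
\]
So the integrals grow at most exponentially in $k$, and $\nu$ vanishes near $0$. This is the mechanism of Pringsheim's theorem on power series with positive coefficients. A related use of symmetry and sign gives the frequency gaps of Franceschini and Savin \cite{FrSa24}. In the classical problem, Hu \cite{Hu26} has linked one such moment of the contact set to fourth order expansions.

In reality, the measure lies near a curved manifold that depends on the measure and is not known to be analytic. We therefore remove the part of the measure within distance $r$ of a given point. The remaining function has an analytic approximate spine, defined as a manifold of critical points, which plays the role of Almgren's center manifold. Let $g_r$ be the critical value. Moving a critical point does not change the critical value to first order, so $\pa_rg_r$ is exactly the potential of the mass being removed. We deduce that $r\mapsto\Delta^kg_r$, evaluated at the given point, is \emph{monotone}. This holds for all $k$ up to an arbitrarily large multiple of $|\log\cE|$, where $\cE$ is an excess.

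If the excess decays to infinite order, we use these formulae with large $k$ and varying centers to show that it vanishes. Otherwise, a single $k$ shows that it is doubling, and we conclude by dimension reduction as in \cite{FS19,FJ21}. The blow-ups display the dichotomy found in \cite{FJ21}: a limiting obstacle problem, for $(-\Delta)^{s-1/2}$, appears only if $a<0$ and $m=n-1$.

\subsection{Notation}
We identify $\R^n$ with the thin space. Open balls in $\R^{n+1}$ and $\R^m$ are denoted by $B_r$ and $B_r'$. For a complex vector $\xi$, $|\xi|$ is its Hermitian norm and $\xi^2:=\sum_i\xi_i^2$. Powers of $\xi^2$ are defined by analytic continuation from real points. We set
\[
\alpha:=n-1+a,\qquad b:=\alpha+\kappa-2,\qquad G(X):=|X|^{-\alpha}.
\]
Then $-L_aG$ is a positive multiple of the Dirac mass, and
\begin{equation}\label{eq:alpha}
0<\alpha<n\qquad\text{and}\qquad b\ge\alpha\ge m-1.
\end{equation}

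\subsection{Structure of the Work}
Section~\ref{sec:prelim} introduces the approximate spines and the excess. Section~\ref{sec:mono} contains the monotonicity formulae. Sections~\ref{sec:ucp} and \ref{sec:blowup} treat points where the excess has infinite and finite order, respectively. We prove Theorem~\ref{thm:main} and its corollaries in Section~\ref{sec:main}, and Theorem~\ref{thm:classical} in Section~\ref{sec:classical}.

\section{Preliminary Results}\label{sec:prelim}

\subsection{Known Facts}
We use the following facts. They hold for all $n\ge1$ and $a\in(-1,1)$.

\smallskip
\noindent(P1) If $u$ is a solution in $B_2$, then $u$ and the density $\phi_u\ge0$ of $-L_au$ with respect to $\cH^n$ on the thin space are H\"older continuous. Their H\"older norms in $B_1$ are at most $C\|u\|_{L^\infty(B_2)}$. See \cite{CSS08} and \cite[Section 2]{FoSp18}.

\smallskip
\noindent(P2) If $X_j,X\in\Sigma_\kappa$, $X_j\to X$, and $r_j\to0$, then $r_j^{-\kappa}u(X_j+r_j\,\cdot\,)\to p_X$ locally uniformly. This is a consequence of the Monneau formula; see \cite{GP09,GR19}.

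\smallskip
\noindent(P3) If $h$ is even, $a$-harmonic, and bounded by $1$ in $B_1$, then $h(\cdot,0)$ extends holomorphically, with bound $C$, to $\{x\in\CC^n:|x|<c\}$. Conversely, if $F$ is holomorphic and bounded by $1$ in the unit ball of $\CC^n$, then
\[
\Ext_aF:=\sum_{j\ge0}\frac{(-1)^jy^{2j}\Delta^jF}{\prod_{i=1}^j2i(2i-1+a)}
\]
converges and is bounded by $C$ in $B_c$. It is the only even $a$-harmonic function with trace $F$. These statements follow by iterating interior estimates for tangential derivatives. In particular, even $a$-harmonic functions are analytic.

\smallskip
\noindent(P4) Let $W\not\equiv0$ be a solution in $\R^{n+1}$. By Almgren's formula, $\log\int_{\pa B_1}W(r\,\cdot\,)^2|y|^a$ is convex in $\log r$, and it is affine on an interval only if $W$ is homogeneous. If $n=1$, only countably many homogeneities occur. See \cite[Propositions 2.7 and A.1]{FoSp18}. The \emph{nodal set} $\cN(W):=\{x:W(x,0)=\phi_W(x)=0\}$ has Hausdorff dimension at most $n-1$. This is Federer's reduction (cf. \cite[Section 8]{FoSp18}): by (P1), nodal points pass to blow-ups, and a non-zero solution $c_1+c_2|y|^{1-a}$ has none.

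\smallskip
\noindent(P5) Let $F$ be holomorphic and bounded by $1$ in $\{t\in\CC^m:|t|<1/4\}$. By the two constants theorem, $\sup_{|t|\le1/8}|F|\le C(\sup_{B'_{1/64}}|F|)^\theta$, where $C$ and $\theta>0$ depend only on $m$.

\subsection{Normalization}
Until the end of Section~\ref{sec:blowup}, we assume that $0\in\tilde\Sigma_\kappa^m$ with $m\ge1$, and we write $p:=p_0$. Choose coordinates $x=(t,z)\in\R^m\times\R^{n-m}$ in which $L(p)=\{z=0\}$. On the thin space, $p=p(z)\ge c|z|^\kappa$. After a rotation in $z$, $p$ attains its minimum over $\{|z|=1\}$ at $e_1$. Set
\[
\cD:=\pa_{z_1}^{\kappa-2}.
\]
Then $\cD p$ is a quadratic form in $z$ with Hessian $(\kappa-2)!\,D_z^2p(e_1)$. This matrix is positive definite, since $p-p(e_1)|z|^\kappa$ has a minimum at $e_1$.

Constants depending only on $n$, $a$, and $p$ are called \emph{universal}. Unless we say otherwise, $c$ and $C$ are positive and universal, and subscripts indicate further dependence. We use a small parameter $\eps>0$, which will be fixed at the end of Section~\ref{sec:ucp}. No constant depends on it.

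\begin{lemma}\label{lem:norm}
There is a universal $R_\circ\ge10$ with the following property. After replacing $u$ by $r_\circ^{-\kappa}u(r_\circ\,\cdot\,)$ with $r_\circ$ small, we have
\[
u=h+G*\mu\quad\text{in }B_{R_\circ},
\]
where $L_ah=0$ and $\mu\ge0$ is a measure on $\Lambda(u)\cap\overline{B_{R_\circ}}$ with density at most $C$. Let $\nu$ be the image of $\mu$ under $(t,z)\mapsto t$, and let $\Sigma:=\Sigma_\kappa^m\cap B_1$. For all $X=(t_X,z_X)\in\Sigma$ and all multi-indices $\gamma$ in $x$ with $|\gamma|\le\kappa$, the following hold.
\begin{enumerate}[(i)]
\item $h(\cdot,0)$ is holomorphic in $\{x\in\CC^n:|x|<10\}$, and $|\pa^\gamma(h-p)|\le\eps$ there.
\item $|z'-z_X|\le\eps|t'-t_X|$ for $(t',z')\in\spt\mu$, and $\int|t'-t_X|^{-\alpha-\kappa}\dd\nu(t')\le\eps/2$.
\item $\pa^\gamma h(X)+\int\pa^\gamma G(X-x')\dd\mu(x')=\pa^\gamma p_X(0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
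Since $\alpha<n$, any measure $\mu'\ge0$ on $\R^n$ with density at most $C$ satisfies
\begin{equation}\label{eq:pot}
0\le G*\mu'\le C\mu'(\R^n)^{1-\alpha/n}.
\end{equation}
Let $\mu$ be the multiple of $-L_au$, restricted to $B_{R_\circ}$, for which $h:=u-G*\mu$ is $a$-harmonic in $B_{R_\circ}$. Write $o(1)$ for quantities that tend to zero with $r_\circ$, uniformly in $X\in\Sigma$. By (P2),
\[
|u(X+Y)-p(Y)|\le o(1)|Y|^\kappa\quad\text{for }|Y|\le4R_\circ,
\]
and so $p_X=p+o(1)$. This gives the first part of (ii). By (P1), the density of $\mu$ is bounded. Its mass is $o(1)$, because $L_ap=0$. So $h-p=o(1)$ by \eqref{eq:pot}, and (P3) gives (i) if $R_\circ$ is large.

Fix $X\in\Sigma$. The restriction $\mu_r$ of $\mu$ to $\{|t'-t_X|<r\}$ is supported in $B_{2r}(X)$. The same argument shows that $r^{-\kappa}(u-G*\mu_r)(X+r\,\cdot\,)\to p_X$ uniformly in $B_1$ as $r\downarrow0$. These functions are $a$-harmonic in $B_1$. Hence,
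\begin{equation}\label{eq:jet}
\pa^\gamma h(X)+\int_{\{|t'-t_X|\ge r\}}\pa^\gamma G(X-x')\dd\mu(x')\to\pa^\gamma p_X(0)\quad\text{for }|\gamma|\le\kappa.
\end{equation}
By \eqref{eq:alpha}, $\Delta_t^{\kappa/2}G>0$ on $\{z=0\}$. By homogeneity, $\Delta_t^{\kappa/2}G\ge c|t|^{-\alpha-\kappa}$ on $\{|z|\le\eps|t|\}$. Both $\Delta_t^{\kappa/2}h(X)$ and $\Delta_t^{\kappa/2}p_X$ are $o(1)$, so \eqref{eq:jet} gives the second part of (ii). Now (iii) follows by dominated convergence.
\end{proof}

\subsection{Approximate Spines}
We call a pair $(t_\circ,r)\in B_1'\times(0,1]$ \emph{admissible} if
\[
\int(r+|t'-t_\circ|)^{-\alpha-\kappa}\dd\nu(t')\le\eps.
\]
Increasing $r$ preserves admissibility. If $X\in\Sigma$, then every pair $(t_X,r)$ is admissible. Define
\[
h_r(x)=h_{t_\circ,r}(x):=h(x)+\int_{\{|t'-t_\circ|\ge r\}}G(x-x')\dd\mu(x').
\]
We omit $t_\circ$ from the notation when it is clear. For a unit vector $\omega\in\R^m$ and $\delta\in(0,1/2)$, consider the convex subsets of $\CC^n$
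\begin{align*}
\Omega_r&:=\{(t,z):|t-t_\circ|<r/4,\ |\re z|<2,\ |\im z|<r/4\},\\
\Omega_r^\omega&:=\{(t_\circ+\zeta\omega,z):\zeta\in\CC,\ |\zeta|<(1-\delta)r,\ |\re z|<2,\ |\im z|<\delta^2r/8\}.
\end{align*}

\begin{lemma}\label{lem:spine}
Let $(t_\circ,r)$ be admissible. Then $h_r$ is holomorphic in $\Omega_r$, and $|\pa^\gamma(h_r-p)|\le C\eps$ there for $|\gamma|\le\kappa$. The set $\{\nabla_z\cD h_r=0\}\cap\Omega_r$ is the graph of a holomorphic map $z=f_r(t)$ over $\{|t-t_\circ|<r/4\}$. This map is real for real $t$, it satisfies $|f_r|+|\nabla f_r|\le C\eps$, and
\begin{equation}\label{eq:dist}
|z-f_r(t)|\le C|\nabla_z\cD h_r(t,z)|\quad\text{in }\Omega_r.
\end{equation}
If $\eps$ is small depending on $\delta$, the same holds in $\Omega_r^\omega$, in the variables $(\zeta,z)$ and with constants $C_\delta$.
\end{lemma}

\begin{proof}
Let $x=(t,z)$, $|t'-t_\circ|\ge r$, and $v:=x'-(t_\circ,\re z)\in\R^n$, so that $|v|\ge|t'-t_\circ|$. If $x\in\Omega_r$, expanding the square gives $|(x-x')^2|\ge|v|^2/8$. Next, both roots of $\zeta\mapsto(\zeta\omega-v)^2$ have modulus $|v|$. Thus,
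\begin{equation}\label{eq:lie}
|(\zeta\omega-v)^2|\ge(|v|-|\zeta|)^2.
\end{equation}
It follows that $|(x-x')^2|\ge\delta^2|v|^2/2$ for $x\in\Omega_r^\omega$. So $|\pa^\gamma G(x-x')|\le C|t'-t_\circ|^{-\alpha-|\gamma|}$ in $\Omega_r$, and the same holds with $C_\delta$ in $\Omega_r^\omega$. Admissibility and Lemma~\ref{lem:norm}(i) give the bounds on $h_r-p$.

The equation $\nabla_z\cD h_r=0$ can be written as
\[
z=\Phi(t,z):=-(D_z^2\cD p)^{-1}\nabla_z\cD(h_r-p)(t,z),\qquad\text{where }|\Phi|+|\nabla\Phi|\le C\eps.
\]
The contraction principle gives a real solution $z_\circ$ for $t=t_\circ$. For the other values of $t$, it gives a solution in the complex ball $\{|z-z_\circ|\le r/8\}$, or in $\{|z-z_\circ|\le\delta^2r/16\}$ in the case of $\Omega_r^\omega$. Uniqueness and the estimates follow from the bound on $\Phi$ and convexity.
\end{proof}

From now on, $\beta$ denotes a multi-index in $z$ with $|\beta|<\kappa$. For an admissible pair, set
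\[
J_r^\beta(t):=\pa_z^\beta h_r(t,f_r(t))\qquad\text{and}\qquad J_r:=(J_r^\beta)_\beta.
\]
These functions are holomorphic and bounded by $C$ for $|t-t_\circ|<r/4$. The \emph{excess} is
\[
\cE(t_\circ,r):=\fm(t_\circ,r)+\sum_\beta r^{|\beta|-\kappa}\sup_{t\in\CC^m,\ |t-t_\circ|\le r/8}|J_r^\beta(t)|,
\quad\text{where}\quad
\fm(t_\circ,r):=\frac{\nu(B_r'(t_\circ))}{r^{\alpha+\kappa}}.
\]
For real $(t,z)$ with $|t-t_\circ|<r/4$ and $|z|\le1$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
h_r(t,z)=\sum_\beta J_r^\beta(t)\frac{w^\beta}{\beta!}+p(w)+O(\eps|w|^\kappa),\qquad w:=z-f_r(t).
\end{equation}
At a contact point, $h_r\le u=0$. Hence, if $\cE(t_\circ,r)\le1$,
\begin{equation}\label{eq:contact}
|z'-f_r(t')|\le Cr\,\cE(t_\circ,r)^{1/\kappa}\quad\text{for }(t',z')\in\spt\mu\text{ with }|t'-t_\circ|\le r/8.
\end{equation}

\begin{lemma}\label{lem:compare}
Let $(t_1,\rho)$ and $(t_\circ,r)$ be admissible, with $|t_1-t_\circ|\le(r-\rho)/8$, $\rho\ge\tau r$, and $\cE(t_\circ,r)\le1$. Then,
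\[
r^{|\beta|-\kappa}|J^\beta_{t_1,\rho}(t)-J^\beta_{t_\circ,r}(t)|\le C_\tau\fm(t_\circ,r)\quad\text{for }|t-t_1|\le\rho/8.
\]
In particular, $\cE(t_1,\rho)\le C_\tau\cE(t_\circ,r)$.
\end{lemma}

\begin{proof}
The function $V:=h_{t_1,\rho}-h_{t_\circ,r}$ is the potential of the part of $\mu$ over $B_r'(t_\circ)\setminus B_\rho'(t_1)$. Let $x:=(t,f_{t_1,\rho}(t))$. By \eqref{eq:dist} and admissibility,
\[
|f_{t_1,\rho}(t)-f_{t_\circ,r}(t)|\le C|\nabla_z\cD V(x)|\le C\eps r.
\]
We expand $\pa_z^\beta h_{t_\circ,r}(t,\cdot)$ around $f_{t_\circ,r}(t)$ and use $\cE(t_\circ,r)\le1$. This gives
\begin{equation}\label{eq:compare}
|J^\beta_{t_1,\rho}(t)-J^\beta_{t_\circ,r}(t)-\pa_z^\beta V(x)|\le Cr^{\kappa-1-|\beta|}|\nabla_z\cD V(x)|.
\end{equation}
To conclude, note that $|\pa_z^\beta V(x)|\le C_\tau r^{\kappa-|\beta|}\fm(t_\circ,r)$ for every $\beta$.
\end{proof}

\begin{lemma}\label{lem:small}
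If $X\in\Sigma$, then $\cE(t_X,r)\le C\eps$ for $0<r\le1$, and $\cE(t_X,r)\to0$ as $r\downarrow0$. Moreover, $\sup_{|t|\le r/8}|f_{0,r}(t)|=o(r)$.
\end{lemma}

\begin{proof}
Take $t_\circ=t_X$. By Lemma~\ref{lem:norm}(iii), for $|\gamma|<\kappa$,
\[
\fm(t_X,r)+r^{|\gamma|-\kappa}|\pa^\gamma h_r(X)|\le C\int_{B_r'(t_X)}|t'-t_X|^{-\alpha-\kappa}\dd\nu.
\]
On the complex ball $\{|x-X|<r/4\}$, the derivatives of $h_r$ of order $\kappa$ are within $C\eps$ of those of $p$. By dominated convergence, they tend uniformly to those of $p_X$. So, in $C^\kappa(\{|x|<1/4\})$, the functions $r^{-\kappa}h_r(X+r\,\cdot\,)$ are within $C\eps$ of $p$ and converge to $p_X$.

The first fact and \eqref{eq:dist} give $|f_r-z_X|\le C\eps r$, and then $\cE(t_X,r)\le C\eps$. Since $p_X$ is close to $p$ and its spine has dimension $m$, this spine is the graph of a linear map $P$ with $|P|\le1$. All derivatives of $p_X$ of order less than $\kappa$ vanish on the complexified graph. So \eqref{eq:dist} gives $f_r(t)=z_X+P(t-t_X)+o(r)$ for $|t-t_X|\le r/8$, and $\cE(t_X,r)\to0$. If $X=0$, then $P=0$.
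\end{proof}

\section{Monotonicity Formulae}\label{sec:mono}

Since $\kappa$ is even, $\cD G(t,0)=q_\circ|t|^{-b}$ with $q_\circ=(\kappa-2)!\binom{-\alpha/2}{\kappa/2-1}\ne0$. Define
\[
K:=q_\circ^{-1}\cD G\qquad\text{and}\qquad g_r(t):=q_\circ^{-1}\cD h_r(t,f_r(t)).
\]
Thus, $g_r(t)$ is the critical value of $q_\circ^{-1}\cD h_r(t,\cdot)$. It is a multiple of one of the $J_r^\beta(t)$.

For $F$ analytic near $t_\circ$ and $k\ge1$, let $\cS_k(F)$ be the average over $\omega\in\mathbb S^{m-1}$ of the coefficient of $\zeta^{2k}$ in $F(t_\circ+\zeta\omega)$. By Pizzetti's formula,
\[
\cS_k(F)=\frac{\Delta^kF(t_\circ)}{\prod_{i=0}^{k-1}(2i+2)(2i+m)}.
\]
In particular, $\cS_k(|\cdot-t'|^{-b})=\lambda_k|t'-t_\circ|^{-b-2k}$, where, by \eqref{eq:alpha},
\begin{equation}\label{eq:lambda}
\lambda_k:=\prod_{i=0}^{k-1}\frac{(b+2i)(b+2i+2-m)}{(2i+2)(2i+m)}\ge ck^{b-m}\ge\frac ck.
\end{equation}
Also, by Cauchy's estimate,
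\begin{equation}\label{eq:cauchy}
|\cS_k(g_r)|\le C(8/r)^{2k}\min\{1,\,r^2\cE(t_\circ,r)\}.
\end{equation}

We first show that $\Delta^kK$ stays positive, for all $k$ at once, when the spine is bent analytically.

\begin{lemma}\label{lem:kernel}
There is a universal integer $R\ge16$ with the following property. Let $\psi:\{\xi\in\CC^m:|\xi|<R/8\}\to\CC^{n-m}$ be holomorphic and real at real points, with $\psi(0)=0$ and $|\psi|\le1$. Then,
\[
\Delta^k\big[K(\xi,\psi(\xi))\big]\ge\tfrac34\Delta^k|\xi|^{-b}\quad\text{on }\mathbb S^{m-1},\quad\text{for all }k\ge1.
\]
\end{lemma}

\begin{proof}
By the binomial series, for $|w|\le c|\xi|$,
\[
K(\xi,w)=|\xi|^{-b}+\sum_{j\ge1}q_j(w)|\xi|^{-b-2j},
\]
where $q_j$ is a $2j$-homogeneous polynomial with $|q_j(w)|\le C^j|w|^{2j}$ on $\CC^{n-m}$. Expand $q_j(\psi(\xi))=\sum_{d\ge2j}P_{j,d}(\xi)$ into homogeneous polynomials. By Cauchy's estimate, $|P_{j,d}|\le(C/R)^d$ on the complex unit sphere. If $R$ is large, the resulting double series converges uniformly in a complex neighborhood of $\mathbb S^{m-1}$. So it can be differentiated term by term.

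On $\mathbb S^{m-1}$, write $P_{j,d}=\sum_{l=0}^dY_l$, where $Y_l$ is a spherical harmonic of degree $l$. Enlarging $C$, we have $\sum_l\|Y_l\|_\infty\le(C/R)^d$. Let $e:=d-2j\in[0,d]$ and $b':=b+2-m\ge1$. Recall that
\[
\Delta\big(|\xi|^\sigma Y_l(\xi/|\xi|)\big)=(\sigma-l)(\sigma+l+m-2)|\xi|^{\sigma-2}Y_l(\xi/|\xi|).
\]
(If $m=1$, then $l\in\{0,1\}$, and the formula still holds.) Thus, on $\mathbb S^{m-1}$,
\[
\frac{\Delta^k(|\xi|^{e-b}Y_l)}{\Delta^k|\xi|^{-b}}=Y_l\prod_{i=0}^{k-1}\Big(1+\frac{l-e}{b+2i}\Big)\Big(1-\frac{l+e}{b'+2i}\Big).
\]
The factors with $i<d$ contribute at most $\prod_{i<d}(Cd/(i+1))^2\le C^d$ in absolute value. If $i\ge d$, both brackets are positive. Since $e\ge0$, their product is at most
\[
\exp\Big(\frac l{b+2i}-\frac l{b'+2i}\Big)\le\exp(Cd/i^2).
\]
So the whole product is bounded by $C^d$, independently of $k$. The terms with $j\ge1$ therefore contribute at most $\sum_{j\ge1}\sum_{d\ge2j}(C/R)^d$ times $\Delta^k|\xi|^{-b}$. This sum is at most $1/4$ if $R$ is large.
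\end{proof}

It will be important that $A$ is arbitrary in the next statement, while $R$ and $c$ do not depend on it.

\begin{proposition}\label{prop:mono}
For every $A\ge1$, there is $\eta_A>0$ such that the following holds if $\eps$ is small depending on $A$. Let $(t_\circ,r_1)$ be admissible, $r_1<r_2\le1/R$, and $k\ge1$. Suppose that
\begin{equation}\label{eq:monohyp}
\cE(t_\circ,Rr)\le\min\{\eta_A,e^{-k/A}\}\quad\text{for all }r\in[r_1,r_2].
\end{equation}
Then,
\[
\cS_k(g_{r_1})-\cS_k(g_{r_2})\ge\frac ck\int_{\{r_1\le|t'-t_\circ|<r_2\}}|t'-t_\circ|^{-b-2k}\dd\nu(t').
\]
\end{proposition}

\begin{proof}
To lighten the notation, we translate the variable $t$ so that $t_\circ=0$.

\smallskip
\noindent{\bf Step 1: An identity.} Let $|t|<r_1/4$ and $r_1\le r<r'\le r_2$. Since $f_{r'}(t)$ is a critical point of $\cD h_{r'}(t,\cdot)$,
\[
g_r(t)-g_{r'}(t)=\int_{\{r\le|t'|<r'\}}K(t-t',f_r(t)-z')\dd\mu+O(|f_r(t)-f_{r'}(t)|^2).
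\]
As $\nu$ has bounded density, \eqref{eq:dist} gives $|f_r(t)-f_{r'}(t)|\le C_{r_1}(r'-r)$. We sum over a partition of $[r_1,r_2]$ and refine it, to obtain
\begin{equation}\label{eq:identity}
g_{r_1}(t)-g_{r_2}(t)=\int_{\{r_1\le|t'|<r_2\}}K(t-t',f_{|t'|}(t)-z')\dd\mu(t',z').
\end{equation}

\smallskip
\noindent{\bf Step 2: Positivity.} Fix $(t',z')\in\spt\mu$ with $r:=|t'|\in[r_1,r_2)$, and let $\eta:=\cE(t_\circ,Rr)$. We compare
\[
K_1(t):=K(t-t',f_r(t)-z')\qquad\text{and}\qquad K_0(t):=K(t-t',f_{Rr}(t)-f_{Rr}(t')).
\]
If $C\eps R\le1$, Lemma~\ref{lem:kernel} applies to $\psi(\xi):=r^{-1}(f_{Rr}(t'+r\xi)-f_{Rr}(t'))$. By homogeneity,
\begin{equation}\label{eq:K0}
\cS_k(K_0)\ge\tfrac34\lambda_kr^{-b-2k}.
\end{equation}

Choose $\delta=\delta(A)$ so that $(1-\delta)^{-2A}\le e^{1/(2\kappa)}$. Let $t=\zeta\omega$ with $|\zeta|<(1-\delta)r$. By Lemma~\ref{lem:spine}, $f_r$ is holomorphic on this disc, and
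\[
|f_r(t)-f_{Rr}(t)|\le C|\nabla_z\cD(h_r-h_{Rr})(t,f_r(t))|\le C_\delta r\eta.
\]
Moreover, $|f_{Rr}(t)-f_{Rr}(t')|\le C\eps r$, and $|z'-f_{Rr}(t')|\le Cr\eta^{1/\kappa}$ by \eqref{eq:contact}. So the second arguments of $K_0$ and $K_1$ differ by at most $C_\delta r\eta^{1/\kappa}$. If $\eps$ and $\eta_A$ are small, both lie in $\{|w|<\delta r/2\}$. For such $w$, \eqref{eq:lie} shows that $K(\zeta\omega-t',w)$ is holomorphic, with $|\nabla_wK|\le C_\delta r^{-b-1}$. Thus, $|K_1-K_0|\le C_\delta\eta^{1/\kappa}r^{-b}$ on the disc. Since $k\le A\log(1/\eta)$, Cauchy's estimate gives
\[
|\cS_k(K_1-K_0)|\le C_\delta\eta^{1/\kappa}(1-\delta)^{-2k}r^{-b-2k}\le C_\delta\eta^{1/(2\kappa)}r^{-b-2k}.
\]
By \eqref{eq:lambda}, $\lambda_k\ge c/(A\log(1/\eta))$. So, if $\eta_A$ is small, \eqref{eq:K0} yields $\cS_k(K_1)\ge\frac12\lambda_kr^{-b-2k}$. Applying $\cS_k$ to \eqref{eq:identity}, we conclude.
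\end{proof}

\section{Unique Continuation}\label{sec:ucp}

In this section, we show that $0$ is an analytic point if
\begin{equation}\label{eq:infinite}
\cE(0,r)=O(r^N)\quad\text{as }r\downarrow0,\quad\text{for every }N.
\end{equation}
We need a version of the excess that behaves well under coverings. For $t\in B_2'$, let
\[
\Theta(t):=\min_{|\bar z|\le1/2}\ \max_{|z|\le1}\big(u(t,z)-2p(z-\bar z)\big)\ge0,
\]
where $z$ and $\bar z$ are real, and define
\[
\cL(t_\circ,r):=-\log\Big(\nu(B_r'(t_\circ))+\sup_{B_r'(t_\circ)}\Theta\Big)\qquad\text{and}\qquad\cL(r):=\cL(0,r).
\]
The function $\cL(r)$ is non-increasing and left-continuous. It may take the value $+\infty$.

\begin{lemma}\label{lem:real}
There is a universal $\theta\in(0,1)$ such that, for every admissible $(t_\circ,r)$,
\begin{align}
\Theta(t)&\le C|J_r(t)|+C\nu(B_r'(t_\circ))^\theta\quad\text{for }t\in B'_{r/4}(t_\circ),\label{eq:ThetaJ}\\
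\cE(t_\circ,r)&\le Cr^{-\alpha-\kappa}\Big(\nu(B_r'(t_\circ))+\sup_{B'_{r/64}(t_\circ)}\Theta\Big)^\theta.\label{eq:ETheta}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:pot}, $0\le u-h_r\le v:=C\nu(B_r'(t_\circ))^{1-\alpha/n}$. Taking $\bar z=f_r(t)$ and using \eqref{eq:taylor}, we get \eqref{eq:ThetaJ}.

Next, we claim that $|J_r(t)|\le C\sigma$ whenever $t\in B'_{r/4}(t_\circ)$, $\sigma>0$, and $\sigma^\kappa\ge\Theta(t)+v$. We may assume that $\sigma\le1/2$. Let $\bar z$ attain the minimum in $\Theta(t)$. Since $u\ge0$, we have $|h_r(t,z)|\le C\sigma^\kappa$ for $|z-\bar z|\le\sigma$. The derivatives of $h_r$ of order $\kappa$ are bounded. So the Taylor polynomial of $h_r(t,\cdot)$ of degree $\kappa-1$ at $\bar z$ obeys the same bound, and $|\pa_z^\beta h_r(t,\bar z)|\le C\sigma$ for every $\beta$. By \eqref{eq:dist}, $|\bar z-f_r(t)|\le C\sigma$, and the claim follows. Now (P5) gives \eqref{eq:ETheta}.
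\end{proof}

By \eqref{eq:ThetaJ}, assumption \eqref{eq:infinite} implies that
\begin{equation}\label{eq:Linf}
\cL(r)/\log(1/r)\to\infty\quad\text{as }r\downarrow0.
\end{equation}
The next lemma propagates smallness from a ball to a larger one. It requires much less smallness on a third, still larger ball.

\begin{lemma}\label{lem:three}
Assume \eqref{eq:infinite}, and let $R_1:=2^{10}R$. There is a universal $c_\circ\in(0,1/2)$ such that, for each $A\ge1$ and $\eps$ as in Proposition~\ref{prop:mono}, the following holds for some $C_A$ and all $\rho\le\rho_\circ(A,u)$. Let $(t_\circ,\rho)$ be admissible, and suppose that
\[
M\ge C_A\log(1/\rho)\qquad\text{and}\qquad\cL(t_\circ,R_1\rho)\ge M/A.
\]
If either $\cL(t_\circ,\rho)\ge M$ or $t_\circ=0$, then $\cL(t_\circ,8\rho)\ge2c_\circ M$.
\end{lemma}

\begin{proof}
We use the lower bound on $M$ to absorb constants and powers of $M$ and $1/\rho$ into exponentials. Let $k:=\lfloor c_1M\rfloor$, where $c_1\le\theta/2$ is small and universal. By \eqref{eq:ETheta},
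\[
\cE(t_\circ,Rr)\le e^{-\theta M/(2A)}\quad\text{for }\rho\le r\le2^{10}\rho.
\]
If $t_\circ=0$, this also holds for $0<r<\rho$, since \eqref{eq:ETheta} and \eqref{eq:Linf} give $\cE(0,Rr)\le e^{-\theta\cL(Rr)/2}$. So \eqref{eq:monohyp} holds on these ranges. For $r$ in them, Proposition~\ref{prop:mono} and \eqref{eq:cauchy} yield
\begin{equation}\label{eq:moment}
\int_{\{r\le|t'-t_\circ|<2^{10}\rho\}}|t'-t_\circ|^{-2k}\dd\nu\le Ck\Big((8/r)^{2k}\cE(t_\circ,r)+(128\rho)^{-2k}\Big).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\nu(B'_{64\rho}(t_\circ))+\sup_{B_\rho'(t_\circ)}\Theta\le e^{-cM}.
\end{equation}
The lemma then follows from \eqref{eq:ETheta} and \eqref{eq:ThetaJ}, both with $r=64\rho$.

Suppose first that $\cL(t_\circ,\rho)\ge M$. Then $\cE(t_\circ,\rho)\le e^{-\theta M/2}$, and \eqref{eq:moment} with $r=\rho$ gives
\[
\nu(B'_{64\rho}(t_\circ))\le e^{-M}+Ck\big(512^{2k}e^{-\theta M/2}+4^{-k}\big).
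\]
This proves \eqref{eq:claim} if $c_1$ is small.

Suppose now that $t_\circ=0$. Letting $r\downarrow0$ in \eqref{eq:moment} and using \eqref{eq:infinite}, we find that
\[
\nu(B_r')\le Ck\Big(\frac r{128\rho}\Big)^{2k}\quad\text{for }r\le64\rho.
\]
Let $J_r^{[i]}$ be the $i$-homogeneous part of the Taylor series of $J_r$ at $0$. By \eqref{eq:infinite}, $J_r^{[i]}\to0$ as $r\downarrow0$. By Lemma~\ref{lem:compare} and Cauchy's estimate,
\[
|J_{r/2}^{[i]}-J_r^{[i]}|\le C(16\rho/r)^ir^{-\alpha-\kappa}\nu(B_r')\quad\text{on }B_\rho'.
\]
We sum over $r=2^{-l}\cdot64\rho$, $l\ge0$. As $k\ge\alpha+\kappa+1$, we obtain $|J^{[i]}_{64\rho}|\le Ck\,4^{-i-k}\rho^{-\alpha-\kappa}$ on $B'_\rho$ for $i\le k$. For $i>k$, we use $|J^{[i]}_{64\rho}|\le C8^{-i}$ on $B_\rho'$. Thus, $|J_{64\rho}|\le e^{-cM}$ on $B_\rho'$, and \eqref{eq:ThetaJ} gives \eqref{eq:claim}.
\end{proof}

\begin{proposition}\label{prop:ucp}
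If $\eps$ is smaller than a universal constant and \eqref{eq:infinite} holds, then $0$ is an analytic point.
\end{proposition}

\begin{proof}
Let $Q:=1/c_\circ$. Fix $N$ with $(4/3)^N\ge2Q$, and set $A:=\max\{Q^{R_1+1},QR_1^N\}$. These constants are universal. We first show that $\cL(r)=\infty$ for some $r>0$. Suppose, to the contrary, that $\cL$ is finite everywhere.

\smallskip
\noindent{\bf Step 1: Two consequences of Lemma~\ref{lem:three}.} Taking $t_\circ=0$ and $M=A\cL(R_1\rho)$, which is allowed by \eqref{eq:Linf}, we get $\cL(\rho)\ge R_1^N\cL(R_1\rho)$ for all small $\rho$. Thus, $\liminf_{r\downarrow0}r^N\cL(r)>0$. So, for some large $j_\circ$,
\begin{equation}\label{eq:gevrey}
\cL((3/4)^j)\ge Q^j\quad\text{for all }j\ge j_\circ.
\end{equation}
Next, let $r$ and $\rho$ be small, let $M\ge C_A\log(1/\rho)$, and suppose that $(t_\circ,\rho)$ is admissible whenever $|t_\circ|\le r$. Enlarging $C_A$ if necessary, we have
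\begin{equation}\label{eq:propagate}
\cL(r)\ge M\ \text{ and }\ \cL(r+R_1\rho)\ge M/A\quad\Longrightarrow\quad\cL(r+2\rho)\ge M/Q.
\end{equation}
Indeed, if $\rho\ge r$, use the lemma with $t_\circ=0$. If $\rho<r$, cover $B'_{r+2\rho}$ by at most $C\rho^{-m}$ balls $B'_{8\rho}(t_\circ)$ with $B_\rho'(t_\circ)\subset B_r'$, and use the lemma in each.

\smallskip
\noindent{\bf Step 2: A sequence of radii.} Define $r_{j_\circ}:=(3/4)^{j_\circ}$ and
\[
r_{j+1}:=\max\{r\le r_j-2^{-j}:\cL(r)\ge Q^{j+1}\},\qquad d_j:=r_j-r_{j+1}\ge2^{-j}.
\]
By \eqref{eq:gevrey} and induction, $r_j$ is well defined and $r_j\ge(3/4)^j$. Since $\cL$ is finite, $r_j\to0$. Hence $\sum_{i\ge j}d_i=r_j\ge(3/4)^j$, and so $d_j>2^{-j}$ for infinitely many $j$.

We claim that $(t_\circ,d_{j+1})$ is admissible if $j$ is large and $|t_\circ|\le r_{j+2}$. For $j_\circ\le i\le j$, points outside $B'_{r_{i+1}}$ are at distance at least $2^{-i-1}$ from $t_\circ$. Also, $d_{j+1}\ge2^{-j-1}$. Therefore,
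\[
\int(d_{j+1}+|t'-t_\circ|)^{-\alpha-\kappa}\dd\nu\le\sum_{i\ge j_\circ}2^{(i+1)(\alpha+\kappa)}e^{-Q^i}+\int_{\{|t'|\ge r_{j_\circ}\}}|t'-t_\circ|^{-\alpha-\kappa}\dd\nu.
\]
The sum is at most $\eps/4$ if $j_\circ$ was chosen large. As $t_\circ\to0$, the last integral converges to a number no larger than $\eps/2$, by Lemma~\ref{lem:norm}(ii). The claim follows.

\smallskip
\noindent{\bf Step 3: The contradiction.} Let $j$ be large, with $d_j>2^{-j}$. By the maximality of $r_{j+1}$, we have $\cL(r)<Q^{j+1}$ for all $r>r_{j+1}$. Consider \eqref{eq:propagate} with $r=r_{j+2}$, $\rho=d_{j+1}$, and $M=Q^{j+2}$. Its first hypothesis holds and its conclusion fails. Thus,
\[
\cL(r_{j+2}+R_1d_{j+1})<Q^{j+2}/A\le Q^{j+1-R_1}\le\cL(r_{j+1-R_1}).
\]
It follows that $r_{j+2}+R_1d_{j+1}>r_{j+1-R_1}$, and so
\[
d_{j+1}>\frac{d_{j+1-R_1}+\dots+d_j}{R_1}.
\]
In particular, $d_{j+1}>2^{-j-1}$, and we can repeat the argument. From $j$ on, then, each gap exceeds the mean of the preceding $R_1$ gaps. So the gaps are bounded below by a positive number, which is impossible.

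\smallskip
\noindent{\bf Step 4: Conclusion.} Let $\cL(r)=\infty$. Then $\nu(B_r')=0$, so $u$ is $a$-harmonic and analytic in $B_r$, and $u=h_{0,r}$ on the thin space. By \eqref{eq:ETheta}, $J_r\equiv0$. Thus, by \eqref{eq:taylor},
\[
\tfrac12p(z-f_r(t))\le u(t,z)\le2p(z-f_r(t))\quad\text{near }0.
\]
So $\Lambda(u)$ is locally the graph of the analytic map $f_r$. At a point $X=(t_1,f_r(t_1))$ of this graph, $u$ vanishes to order exactly $\kappa$, by (P3). Its leading term $p_X$ is comparable to $|z-\nabla f_r(t_1)t|^\kappa$ on the thin space. Being $\kappa$-homogeneous, it is a polynomial in $z-\nabla f_r(t_1)t$ alone there. Hence, $X\in\tilde\Sigma_\kappa^m$.
\end{proof}

We now fix $\eps$, so small that all of the above holds with this value of $A$. By Lemma~\ref{lem:small}, we can also require that \eqref{eq:monohyp} holds with $k=1$ for every center $t_X$, $X\in\Sigma$, and every $r\le1/R$.

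\section{Blow-up Analysis}\label{sec:blowup}

In this section, we assume that \eqref{eq:infinite} fails. The center is $t_\circ=0$ unless we indicate otherwise, and we write $\cE(r)$ and $\fm(r)$. Constants may now depend on $u$.

\begin{lemma}\label{lem:doubling}
For all small $r$, $0<\cE(2r)\le C\cE(r)$.
\end{lemma}

\begin{proof}
For $k\ge1$, let
\[
T_k(r):=r^{2k-2}\Big(1+\int(r+|t'|)^{-b-2k}\dd\nu\Big).
\]
Summing over $\rho=2^lr\le1$ with $l\ge0$, we have $\sum_\rho(r/\rho)^{2k-2}\fm(\rho)\le C_kT_k(r)$. Let $\Pi$ denote the Taylor polynomial at $0$ of degree $2k+\kappa-1$. Write
\[
J_{2r}^\beta=J_{\rho_1}^\beta+\sum_{\rho=2r,4r,\dots,\rho_1/2}(J_\rho^\beta-J_{2\rho}^\beta),\qquad\rho_1\in(1/2,1].
\]
By Lemma~\ref{lem:compare}, each term in the sum is at most $C\rho^{\kappa-|\beta|}\fm(2\rho)$ on $\{|t|\le\rho/8\}$. Applying the Schwarz lemma to the Taylor remainder of each term, we get
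\begin{equation}\label{eq:remainder}
\fm(2r)+r^{|\beta|-\kappa}\sup_{|t|\le r/4}|J_{2r}^\beta-\Pi J_{2r}^\beta|\le C_kT_k(r).
\end{equation}
By \eqref{eq:remainder} and Lemma~\ref{lem:compare}, the polynomial $r^{|\beta|-\kappa}\Pi J^\beta_{2r}$ is bounded by $C_k(\cE(r)+T_k(r))$ on $\{|t|\le r/8\}$. So it satisfies such a bound on $\{|t|\le r/4\}$, and
\[
\cE(2r)\le C_k(\cE(r)+T_k(r)).
\]
It remains to find $k$ such that $T_k(r)\le C\cE(r)$ for small $r$.

Suppose that $\int|t'|^{-b-2k}\dd\nu=\infty$ for some $k$. Since $\cE(r)\to0$, Proposition~\ref{prop:mono} applies with this $k$, a fixed small $r_2$, and any $r_1=r<r_2$. With \eqref{eq:cauchy} and $\fm\le\cE$, it gives
\[
r^{2-2k}T_k(r)\le C\big(r^{2-2k}\cE(r)+1\big).
\]
The left side tends to infinity as $r\downarrow0$. So $T_k(r)\le C\cE(r)$ for small $r$.

Suppose instead that all of these integrals are finite. Then $T_k(r)\le C_kr^{2k-2}$ for every $k$, and $\fm(r)=O(r^N)$ for every $N$. By Lemma~\ref{lem:compare}, each Taylor coefficient of $J_r$ at $0$ converges as $r\downarrow0$, with error $O(r^N)$ for every $N$. If all the limits were zero, \eqref{eq:remainder} would imply \eqref{eq:infinite}. So one of them is not zero, and $\cE(r)\ge cr^i$ for some $i$. Any $k$ with $2k-2\ge i$ will do.
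\end{proof}

By Lemmas~\ref{lem:compare} and \ref{lem:doubling}, for each $\tau>0$, $\cE(\tau r)$ and $\cE(r)$ are comparable as $r\downarrow0$. Given $r_j\downarrow0$, we define
\[
\nu_j(S):=\frac{\nu(r_jS)}{r_j^{\alpha+\kappa}\cE(r_j)}\qquad\text{and}\qquad
J^\beta_{j;\tau}(t):=\frac{J^\beta_{\tau r_j}(r_jt)}{r_j^{\kappa-|\beta|}\cE(r_j)}.
\]
The \emph{accumulation set} $\cA\subset\R^m$ consists of all subsequential limits of sequences $t_{X_j}/r_j$ with $X_j\in\Sigma$. When $\alpha<m$, we set $\bar a:=\alpha-m+1\in[0,1)$. This case occurs exactly when $a<0$ and $m=n-1$. Then $|(t,y)|^{-\alpha}$ is a multiple of the fundamental solution of $L_{\bar a}$ in $\R^{m+1}$.

\begin{proposition}\label{prop:blowup}
Along a subsequence, $\nu_j\rightharpoonup\nu_\infty$ in $\R^m$, and, for every $\tau>0$, $J_{j;\tau}\to J_{\infty;\tau}$ locally uniformly in $\{|t|<\tau/8\}$. Let $\cA$ be the accumulation set of this subsequence. Then,
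\begin{enumerate}[(i)]
\item For $\tau<\tau'$ and $|t|<\tau/8$,
\[
J^\beta_{\infty;\tau}(t)-J^\beta_{\infty;\tau'}(t)=\int_{\{\tau\le|t'|<\tau'\}}\pa_z^\beta G(t-t',0)\dd\nu_\infty(t').
\]
\item If $\alpha\ge m$, then $\nu_\infty=0$. If $\alpha<m$, the formula
\[
W(t,y):=\Ext_{\bar a}J^0_{\infty;\tau}(t,y)+\int_{B_\tau'}|(t-t',y)|^{-\alpha}\dd\nu_\infty(t'),\qquad|(t,y)|<c\tau,
\]
defines a solution to \eqref{eq:TOP} in all of $\R^{m+1}$, with $\bar a$ in place of $a$.
\item If $\nu_\infty\ne0$, then $W\not\equiv0$ and $\cA\subset\cN(W)$.
\item If $\nu_\infty=0$, the $J_{\infty;\tau}$ are restrictions of one entire map $J_\infty\not\equiv0$, which vanishes on $\cA$.
\end{enumerate}
In particular, $\dim_\cH\cA\le m-1$.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1: Compactness.} The $\nu_j$ are locally uniformly bounded, so we may assume that they converge. For now, we use only radii $\tau$ with $\nu_\infty(\pa B_\tau')=0$. By (ii) and (P1), this will turn out to be no restriction. By Montel's theorem, we may assume that $J_{j;\tau}$ converges for each $\tau$ in a sequence tending to infinity.

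Since $u=p+o(|x|^\kappa)$, contact points near $0$ satisfy $|z'|=o(|t'|)$. Also, $f_{\tau r_j}(r_jt)=o(r_j)$ by Lemma~\ref{lem:small}. Apply \eqref{eq:compare} to the radii $\tau r_j$ and $\tau'r_j$, and divide by $r_j^{\kappa-|\beta|}\cE(r_j)$. The term $\pa_z^\beta V$ then tends to the integral in (i). The right side tends to zero, since $\nabla_z\cD G$ is odd in $z$ and so vanishes on $\{z=0\}$. This proves convergence for all $\tau$, as well as (i).

\smallskip
\noindent{\bf Step 2: The limit problem.} For $t\in B'_{\tau/8}$, let
\[
U(t):=J^0_{\infty;\tau}(t)+\int_{B_\tau'}|t-t'|^{-\alpha}\dd\nu_\infty(t').
\]
By (i), $U$ does not depend on $\tau$. Let $x_j=(t_j,z_j)\to0$ be contact points with $t_j/r_j\to t_*$, and take $\tau>8|t_*|$. By \eqref{eq:taylor},
\[
0=u(x_j)\ge\sum_\beta J^\beta_{\tau r_j}(t_j)\frac{w_j^\beta}{\beta!}+\int_{\{|t'|<\tau r_j\}}G(x_j-x')\dd\mu,\qquad w_j=o(r_j).
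\]
Divide by $r_j^\kappa\cE(r_j)$. The terms with $\beta\ne0$ tend to zero, and the integral is lower semicontinuous under weak convergence. So $U(t_*)\le0$. In particular,
\begin{equation}\label{eq:Uneg}
U\le0\quad\text{on }\spt\nu_\infty\cup\cA.
\end{equation}
If $\alpha\ge m$, then $U=\infty$ at $\nu_\infty$-almost every point, because the lower $m$-dimensional density of $\nu_\infty$ is positive $\nu_\infty$-almost everywhere. Hence, $\nu_\infty=0$.

Let $\alpha<m$. The inequality $u\ge0$ on the graph of $f_{\tau r_j}$ gives
\[
J^0_{j;\tau}(t)+\int_{B'_\tau}|t-t'|^{-\alpha}\dd\nu_j\ge0\quad\text{in }B'_{\tau/8}.
\]
This passes to the limit in the sense of distributions. A Riesz potential is at every point the limit of its averages, so $U\ge0$ everywhere. By (i) and (P3), $W$ is well defined, $W(\cdot,0)=U$, and $-L_{\bar a}W$ is a positive multiple of $\nu_\infty$. By \eqref{eq:Uneg}, $W=0$ on $\spt\nu_\infty$. A Riesz potential whose restriction to the support of its measure is continuous is continuous everywhere \cite[Chapter I]{Lan72}. So $W$ is continuous and, being a bounded supersolution locally, has locally finite energy. This proves (ii).

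\smallskip
\noindent{\bf Step 3: Accumulation points.} Let $t_*\in\cA$. After passing to a subsequence, $\xi_j:=t_{X_j}/r_j\to t_*$ with $X_j\in\Sigma$. Apply Proposition~\ref{prop:mono} at the center $t_{X_j}$, with $k=1$ and outer radius $r_j$, and let the inner radius tend to zero. By \eqref{eq:cauchy} and Lemmas~\ref{lem:small}, \ref{lem:compare}, and \ref{lem:doubling},
\begin{equation}\label{eq:uniform}
\int_{B_1'(\xi_j)}|t'-\xi_j|^{-\alpha-\kappa}\dd\nu_j\le C\,\frac{\cE(t_{X_j},r_j)}{\cE(r_j)}\le C,
\end{equation}
where the last constant may depend on $t_*$.

Suppose that $\nu_\infty\ne0$. Then $\alpha<m$ and $W\not\equiv0$. By \eqref{eq:Uneg}, $W(t_*,0)=0$. By \eqref{eq:uniform}, $|t'-t_*|^{-\alpha-\kappa}\phi_W(t')$ is integrable near $t_*$. Since $\alpha+\kappa>m$ and $\phi_W$ is continuous, $\phi_W(t_*)=0$. This proves (iii).

Suppose that $\nu_\infty=0$. By (i), $J_\infty$ is well defined and entire. If it vanished identically, Lemma~\ref{lem:compare} would give $\cE(r_j)=o(\cE(r_j))$. So $J_\infty\not\equiv0$. Fix $\tau>8|t_*|$. By Lemma~\ref{lem:norm}(iii) and \eqref{eq:uniform}, for any $\sigma\in(0,1)$,
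\[
\frac{|\pa_z^\beta h_{\tau r_j}(X_j)|}{r_j^{\kappa-|\beta|}\cE(r_j)}\le C\int_{B'_\tau}|t'-\xi_j|^{-\alpha-|\beta|}\dd\nu_j\le C\sigma+C\sigma^{-\alpha-\kappa}\nu_j(B_\tau').
\]
So the left side tends to zero for every $\beta$. By \eqref{eq:dist}, $|z_{X_j}-f_{\tau r_j}(t_{X_j})|=o(r_j\cE(r_j))$. Taylor's formula at $X_j$ now gives $J_{j;\tau}(\xi_j)\to0$, which proves (iv).

The bound on $\dim_\cH\cA$ follows from (P4) in case (iii), and from analyticity in case (iv).
\end{proof}

When $m=1$, the blow-ups are homogeneous, and we can say more.

\begin{lemma}\label{lem:isolated}
If $m=1$, then $0$ is isolated in $\Sigma$.
\end{lemma}

\begin{proof}
If $\alpha\ge1$, set $I_r^\beta:=J_r^\beta$ and $W_r:=W:=0$, and omit the terms containing $\bar a$ below. If $\alpha<1$, then $n=2$ and $\beta$ is an integer. In this case, define $c_\beta$ by $\pa_z^\beta G(t,0)=c_\beta\pa_t^\beta|t|^{-\alpha}$, so that $c_\beta=0$ for odd $\beta$, and set
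\[
I_r^\beta:=J_r^\beta-c_\beta\pa_t^\beta J_r^0\qquad\text{and}\qquad W_r:=\Ext_{\bar a}J_r^0+\int_{B_r'}|(t-t',y)|^{-\alpha}\dd\nu(t').
\]
With $c$ small and $D$ the unit disc in $\R^2$, let
\[
H(r):=\sum_\beta r^{2|\beta|}\int_0^{2\pi}|I_r^\beta(cre^{i\vartheta})|^2\dd\vartheta+\int_DW_r(cr\,\cdot\,)^2|y|^{\bar a}.
\]

Consider a blow-up as in Proposition~\ref{prop:blowup}. By part (i), the limits of the rescaled $I^\beta_{\tau r_j}$ do not depend on $\tau$. So they define entire functions $I^\beta$. If $\alpha<1$, the rescaled $W_{\tau r_j}$ converge to $W$ in $L^2$, because $t'\mapsto|(t-t',y)|^{-\alpha}$ is continuous with values in $L^2_{\rm loc}(\R^2)$. Therefore,
\[
\frac{H(\tau r_j)}{r_j^{2\kappa}\cE(r_j)^2}\to H_\infty(\tau):=\sum_\beta\tau^{2|\beta|}\int_0^{2\pi}|I^\beta(c\tau e^{i\vartheta})|^2\dd\vartheta+\int_DW(c\tau\,\cdot\,)^2|y|^{\bar a}.
\]
By parts (iii) and (iv), $H_\infty>0$. By Parseval's identity and (P4), $H_\infty$ is a superposition of functions whose logarithms are convex in $\log\tau$. So the Cauchy--Schwarz inequality gives
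\begin{equation}\label{eq:convex}
\frac{H_\infty(2)}{H_\infty(1)}\le\frac{H_\infty(4)}{H_\infty(2)}.
\end{equation}
If equality holds, all of these functions are multiples of one power $\tau^{2\lambda}$. In that case, $W$ is $\lambda$-homogeneous, each $I^\beta$ is zero or a monomial of degree $\lambda-|\beta|$, and both sides of \eqref{eq:convex} equal $4^\lambda$. By (P4), this number lies in a fixed countable set $S$.

Since every sequence of radii has a subsequence as above, $N_l:=H(2^{1-l})/H(2^{-l})$ is defined for large $l$ and bounded. We claim that it converges. If not, choose $\sigma\notin S$ strictly between its lower and upper limits. Then $N_{l-1}\le\sigma\le N_l$ for infinitely many $l$. Blowing up along these radii $2^{-l}$, we get
\[
\frac{H_\infty(4)}{H_\infty(2)}\le\sigma\le\frac{H_\infty(2)}{H_\infty(1)}.
\]
So equality holds in \eqref{eq:convex} and $\sigma\in S$, a contradiction. Hence, $N_l$ converges, and equality holds in \eqref{eq:convex} for every blow-up along dyadic radii.

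Suppose now that $X_j\to0$ with $X_j\in\Sigma\setminus\{0\}$. For large $j$, $t_{X_j}\neq0$, and we choose dyadic $r_j$ with $1\le|t_{X_j}|/r_j<2$. The accumulation set of the resulting blow-up contains a point $t_*\ne0$. If $\nu_\infty\ne0$, then $\cN(W)$ contains a half-line by homogeneity, which contradicts (P4). If $\nu_\infty=0$, each $J_\infty^\beta$ is zero or a monomial. As $J_\infty(t_*)=0$, they are all zero, which contradicts Proposition~\ref{prop:blowup}(iv).
\end{proof}

\section{The Main Results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We treat the three statements in turn.
\begin{enumerate}[(i)]
\item If $X\in\tilde\Sigma_\kappa^0$, then $p_X>0$ on $\R^n\setminus\{0\}$, so $X$ is isolated in $\Lambda(u)$. By (P1), $L_au=0$ near $X$, and by (P3), $u$ is analytic there.

\item Move a point of $E_{\kappa,1}$ to the origin, and normalize as in Lemma~\ref{lem:norm}. By Proposition~\ref{prop:ucp}, \eqref{eq:infinite} fails. So Lemma~\ref{lem:isolated} applies.

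\item Suppose that $\cH^d(E_{\kappa,m})>0$ for some $d>m-1$. We use the standard density argument \cite[Lemma 3.5]{FS19}. It gives a point $X_\circ\in E_{\kappa,m}$ and radii $r_j\downarrow0$ with
\[
\cH^d_\infty(E_{\kappa,m}\cap B_{r_j}(X_\circ))\ge cr_j^d.
\]
Moreover, along any subsequence, the accumulation points of the sets $(E_{\kappa,m}-X_\circ)/r_j$ form a set of positive $\cH^d_\infty$ measure. Move $X_\circ$ to the origin and normalize. By Proposition~\ref{prop:ucp}, \eqref{eq:infinite} fails, and we pass to the subsequence of Proposition~\ref{prop:blowup}. Contact points near $0$ satisfy $|z|=o(|t|)$, so all of the accumulation points lie in $\cA\times\{0\}$. This set has dimension at most $m-1$, a contradiction.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{cor:general} and \ref{cor:nondeg}]
Recall that $\tilde\Sigma_\kappa^{n-1}=\Sigma_\kappa^{n-1}$, and let
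\[
E:=\bigcup_{\kappa\in2\N}\Big(E_{\kappa,n-1}\cup\bigcup_{m\le n-2}\Sigma_\kappa^m\Big).
\]
By Theorem~\ref{thm:main} and the $C^1$ coverings of \cite{GP09,GR19}, $\dim_\cH E\le n-2$, and $E$ is countable if $n=2$. The points of $\Sing(u)\setminus E$ are exactly the analytic points with $m=n-1$. By Definition~\ref{def:an}, they form an open subset of $\Lambda(u)$ with the stated properties. In the non-degenerate case, $\Gamma(u)=\Reg(u)\cup\Sing(u)$ by \cite{BFR18}, and $\Reg(u)$ is relatively open and analytic by \cite{CSS08,KRS19}.
\end{proof}

\section{Final Remark: The Classical Obstacle Problem}\label{sec:classical}

After Lemma~\ref{lem:norm}, our estimates on $u$ take place entirely in $\R^n$. They therefore also cover the endpoint $\alpha=n-2$.

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Let $\kappa=2$, $\alpha=n-2$, and $G(x)=|x|^{2-n}$. Then \eqref{eq:alpha} holds. The blow-up $p_X$ at a singular point is a non-negative quadratic form with $\Delta p_X=\phi(X)$, so it is positive away from its kernel. Property (P2) holds by \cite{Caf98,Mon03}.

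Let $0\in\Sigma^m$, and rescale as in Lemma~\ref{lem:norm}. Let $\mu$ be the multiple of $\phi\chi_{\{u=0\}}\dd x$, restricted to the ball of radius $R_\circ$, for which $h:=u-G*\mu$ solves $\Delta h=\phi$ in that ball. This measure is non-negative and has bounded density. Its rescalings at a singular point $X$ tend to zero locally, because $\Delta p_X=\phi(X)$. Moreover, $\phi(X+r\,\cdot\,)\to\phi(X)$ uniformly on bounded subsets of $\CC^n$. So the proof of Lemma~\ref{lem:norm} applies, with interior analytic estimates for Poisson's equation in place of (P3).

The rest of Sections~\ref{sec:prelim}--\ref{sec:blowup} uses only \eqref{eq:alpha}, the expansion $u=p+o(|x|^\kappa)$, the conclusions of Lemma~\ref{lem:norm}, and that $u\ge0$ with $u=0$ on $\spt\mu$. In Step 4 of Proposition~\ref{prop:ucp}, $u=h_{0,r}$ is analytic by Lemma~\ref{lem:spine}. In Proposition~\ref{prop:blowup}, the case $\alpha<m$ is now $m=n-1$, and $W$ solves the thin obstacle problem with $\bar a=0$. In Lemma~\ref{lem:isolated}, only the case $\alpha\ge1$ occurs. We conclude as in the proof of Theorem~\ref{thm:main}.
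\end{proof}

\end{document}
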